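\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\sech}{sech}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\ka}{\kappa}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\tU}{\widetilde{\mathcal{U}}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\oP}{o_{\mathbb{P}}}
\begin{document}
\title[Soliton resolution for 2D Toda]{Soliton resolution outside the sound cone
for 2D Toda with transversally ergodic data}
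\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$2$D Toda, line solitons, soliton resolution, Lyapunov exponents,
transverse stability}
\subjclass[2020]{Primary 35B40, 37K40; Secondary 35B35, 37H15}
\begin{abstract}
Line solitons of the $2$-dimensional Toda lattice ($2$D Toda) have finite energy
per unit length. We study the solutions with finite energy per unit length that
are ergodic in the transverse variable. This class contains periodic,
quasi-periodic and random data of any size. We prove that at supersonic
velocities every such solution resolves, in mean energy, into locally straight
line solitons. The solitons correspond one-to-one to the isolated Lyapunov
exponents of the Lax pair. We also prove that line solitons of any size are
nonlinearly stable under ergodic perturbations, which do not decay along the
crest, and that every nontrivial disturbance with mean zero emits line solitons
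in both directions.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}
This paper is about the long time behavior of large solutions of the
$2$-dimensional Toda lattice
\begin{equation}
\label{eq:toda}
(\pd_t^2-\pd_y^2)q_n=e^{R_n}-e^{R_{n-1}}\,,\qquad R_n=q_{n+1}-q_n\,,
\end{equation}
where $(n,t,y)\in\Z\times\R^2$. Put $t=x+s$ and $y=x-s$, so that
$\pd_x=\pd_t+\pd_y$ and $\pd_s=\pd_t-\pd_y$. Then $V_n=e^{R_n}-1$ solves the
integrable equation $\pd_x\pd_s\log(1+V_n)=V_{n+1}-2V_n+V_{n-1}$
(\cite{Hirota,Mik}), a semi-discrete counterpart of the KP-II equation.

We describe a solution by $z_n=(R_n,p_n,w_n)$, where $p_n=\pd_tq_n$ and
$w_n=\pd_yq_n$. The energy of a cross section $y=\mathrm{const}$ is
\begin{equation*}
H(z)=\sum_{n\in\Z}h(z_n)\,,\quad h(R,p,w)=F(R)+\frac{p^2+w^2}2\,,\quad
F(R)=e^R-1-R\,.
\end{equation*}
For $\ka>0$, let $c(\ka)=\sinh\ka/\ka$, $E(\ka)=\sinh2\ka-2\ka$ and
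\begin{equation*}
Z^\pm_\ka(\xi)=\bigl(\log(1+\sinh^2\ka\sech^2\ka\xi),\
\mp\sinh^2\ka\sech\ka\xi\sech\ka(\xi-1),\ 0\bigr)\,.
\end{equation*}
Then $z_n=Z_\ka^\pm(n\mp c(\ka)t)$ is a line soliton, and its energy per unit
length is $E(\ka)$. It is faster than the sound speed $c(0):=1$.

For solutions independent of $y$, the stability of solitons was proved in
\cite{BHW,Miz09,MP}. Moreover, sufficiently decaying data of any size split into
solitons outside the sound cone (\cite{KT}), and the solitons are given by the
eigenvalues of a Jacobi matrix. See \cite{ES} for the corresponding theorem on KdV
and \cite{GGM} for the Benjamin--Ono equation.

In two dimensions, Mizumachi \cite{Miz25} proved that the line solitons of
\eqref{eq:toda} are linearly stable in exponentially weighted spaces, as a step
toward nonlinear stability. Yamazaki \cite{Ya} proved linear stability of small
line solitary waves of FPU lattices. For KP-II, nonlinear stability was proved
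for small periodic perturbations in \cite{MT} and for small decaying perturbations
in \cite{Miz15,Miz18,Pom}. These two-dimensional results start near a given line
soliton. We ask whether line solitons emerge from an arbitrary disturbance
supported near a line, however large and irregular it is along that line, and which
ones emerge.

Let $(\theta_y)_{y\in\R}$ be a measurable, measure preserving, ergodic flow on a
standard probability space $(\Omega,\mathbb{P})$. A function is \emph{stationary}
if $f(y,\omega)=f(0,\theta_y\omega)$. For integrable $f$, the expectation $\E f$ is
almost surely the average of $f$ over $y\in\R$. An \emph{ergodic datum} is a
stationary function $z(0,y)\in(\ell^2)^3$ such that
\begin{equation*}
\pd_yR_n=w_{n+1}-w_n\,,\qquad \cE:=\E H(z)<\infty\,.
\end{equation*}
It generates a global solution with conserved $\cE$ (Lemma~\ref{lem:wp}), which we
call an \emph{ergodic solution}. If $\Omega$ is a circle, these are all the finite
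energy solutions on a cylinder. If $\Omega$ is a torus, they are quasi-periodic in
$y$. A stationary ergodic random impulse $p_0(y)$ with finite variance is another
example.

Let $(e^{\pm\pd}f)_n=f_{n\pm1}$, $\Lambda=e^{R/2}e^{\pd}$ and
$J^\pm=\Lambda+\Lambda^*\mp p$. Let $U^\pm(y_2,y_1)$ be the propagator on $\ell^2$ of
\begin{equation}
\label{eq:cocycle}
2\pd_y\psi=J^\pm(0,y)\psi\,.
\end{equation}
Its Lyapunov exponents are the nonrandom numbers defined by
\begin{equation*}
\lambda_1^\pm+\dots+\lambda_k^\pm
=\lim_{y\to\infty}\frac1y\log\|{\wedge^k}U^\pm(y,0)\|\,.
\end{equation*}
They are nonincreasing and tend to $1$. We write $\lambda_j^\pm=\cosh\ka_j^\pm$
with $\ka_j^\pm\ge0$, and $c_j^\pm=c(\ka_j^\pm)$.

\begin{theorem}
\label{thm:main}
Let $z$ be an ergodic solution of \eqref{eq:toda}. The exponents
$\lambda_j^\pm>1$ are simple, and
$\sum_jE(\ka_j^+)+\sum_jE(\ka_j^-)\le\cE$.
For each $\ka_j^\pm>0$ there is a function $X_j^\pm(t,y)$, stationary in $y$, with
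$\E|t^{-1}X_j^\pm\mp c_j^\pm|\to0$ as $t\to\infty$, such that for every $b>1$,
\begin{equation}
\label{eq:main}
\lim_{t\to\infty}\E\sum_{\pm n\ge bt}
h\Bigl(z_n(t,y)-\sum_{j:\,c_j^\pm\ge b}
Z^\pm_{\ka_j^\pm}\bigl(n-X_j^\pm(t,y)\bigr)\Bigr)=0\,.
\end{equation}
\end{theorem}

\begin{remark}
We assume no smallness, no decay or regularity beyond finite mean energy, no mixing
and no spectral condition. Infinitely many solitons are allowed. Since the third
component of $Z^\pm_\ka$ is zero, \eqref{eq:main} shows that $\pd_yq\to0$ in the
supersonic region. Thus the solitons become locally straight, and their amplitudes
are the same along the whole crest and for almost every realization. The same
amplitudes appear as $t\to-\infty$, by the symmetry (S3) of
Section~\ref{sec:jost}.
\end{remark}
\begin{remark}
For data of period $L$, the numbers $e^{L\lambda_j^\pm}>e^L$ are the moduli of the
Floquet multipliers of \eqref{eq:cocycle} outside the disk of radius $e^L$.
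We know of no earlier result that identifies the solitons generated by data that
are quasi-periodic or random in the transverse variable.
\end{remark}
\begin{remark}
Theorem~\ref{thm:main} does not describe the region $|n|\le t+o(t)$. We expect the
rest of the solution to disperse there, but we do not prove it. Perturbations that
decay as $y\to\pm\infty$ have zero mean energy and are not the subject of this
paper.
\end{remark}

The proof compares two bounds for the energy in $n\ge bt$. For the upper bound, we
remove the Lyapunov exponents one at a time by Darboux transformations. Each step
removes the mean energy $E(\ka_j)$, and the energy of what remains cannot move
faster than the next soliton. For the lower bound, we show that the $j$-th
Oseledets vector of \eqref{eq:cocycle} travels with speed $c_j$. This forces energy
at least $E(\ka_j)$ to lie near $n=c_jt$, with equality only for a line soliton.
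The two bounds coincide.

B\"acklund and Miura transformations have been used in stability theory in, e.g.,
\cite{MV,MP,MT,Miz25,Pom}, and the removal of an eigenvalue of a Jacobi matrix is
classical (\cite{GT}). The main new points here are the energy identity for the
removal of a Lyapunov exponent (Proposition~\ref{prop:energy}), the motion of the
Oseledets vectors (Lemma~\ref{lem:travel}), and the bound for the speed of energy
(Proposition~\ref{prop:speed}). The last one is delicate because data with
$\lambda_1^+$ close to $1$ may contain long, rare pieces of fast solitons.

Together with Theorem~\ref{thm:main}, the next theorem gives orbital and asymptotic
stability of line solitons of any size. The constants do not depend on
$(\Omega,\mathbb{P},\theta)$. In particular, they are uniform in the period.
\begin{theorem}
\label{thm:stab}
Let $z$ be an ergodic solution of \eqref{eq:toda}.
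\begin{itemize}
\item[\rm(i)] Let $z^*=(R^*,p^*,0)\in(\ell^2)^3$ be nonrandom and independent of
$y$, for instance a multi-soliton. There is a $C$ depending only on $z^*$ such that
$$|\lambda_j^\pm(z)-\lambda_j^\pm(z^*)|\le Cj\{\E H(z(0)-z^*)\}^{1/2}
\quad\text{for every $j$.}$$
\item[\rm(ii)] For every $\ka>0$ and $\eps>0$, there is a $\delta>0$ such that
$\E H(z(0)-Z^+_\ka)\le\delta$ implies
$$\sup_{t\in\R}\E\inf_{X\in\R}H\bigl(z(t,y)-Z^+_\ka(\cdot-X)\bigr)\le\eps\,.$$
\end{itemize}
\end{theorem}

Finally, pure fluctuations always produce coherent waves.
\begin{theorem}
\label{thm:noise}
Let $z$ be an ergodic solution with $\cE>0$ and $\E R_n(0)=\E p_n(0)=0$ for every
$n$. Then $\ka_1^+>0$ and $\ka_1^->0$.
\end{theorem}

Section~\ref{sec:jost} collects the properties of the Lax pair and of its Lyapunov
exponents. In Section~\ref{sec:motion} we follow the positive Jost function in time.
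Section~\ref{sec:darboux} treats the Darboux transformation, and
Section~\ref{sec:speed} bounds the speed of energy. The three theorems are proved in
Section~\ref{sec:proof}.

\section{Jost functions and Lyapunov exponents}
\label{sec:jost}
We write $\|\cdot\|$ and $\la\cdot,\cdot\ra$ for the norm and the inner product of
the real space $\ell^2(\Z)$. Let $h^\pm=F(R)+(p\pm w)^2/2$ and
$H^\pm(z)=\sum_nh^\pm(z_n)$, so that $2h=h^++h^-$. We often use
\begin{equation}
\label{eq:F}
\begin{gathered}
(e^{R/2}-1)^2\le F(R)\,,\qquad |R|+|e^R-1|\lesssim F(R)^{1/2}+F(R)\,,\\
F(R+r)=e^rF(R)+F(r)+R(e^r-1)\,,
\end{gathered}
\end{equation}
and the consequence
\begin{equation}
\label{eq:h}
h(z+\zeta)\le C_M(h(z)+|\zeta|^2)\quad\text{for $z,\zeta\in\R^3$ with $|\zeta|\le M$.}
\end{equation}

By a solution of \eqref{eq:toda} we mean a $q$ such that $R\in C(\R^2;\ell^2)$ and
each $q_n$ satisfies d'Alembert's formula. In particular,
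\begin{equation}
\label{eq:char}
(p_n\pm w_n)(t,y)=(p_n\pm w_n)(0,y\pm t)
+\int_0^t(e^{R_n}-e^{R_{n-1}})(t',y\pm(t-t'))\,dt'\,.
\end{equation}
We use the Lax pair in the symmetric gauge:
\begin{equation}
\label{eq:lax}
\pd_x\psi=A\psi\,,\quad \pd_s\psi=B\psi\,,\qquad
A=\Lambda^*-\tfrac12\pd_xq\,,\quad B=-\Lambda+\tfrac12\pd_sq\,.
\end{equation}
Here $A$ is lower triangular, $B$ is upper triangular and $A-B=J^+$. The following
standard lemma is proved in Appendix~\ref{sec:app}.

\begin{lemma}
\label{lem:wp}
Let $R(0)\in H^1_{loc}(\R;\ell^2)$ and $p(0),w(0)\in L^2_{loc}(\R;\ell^2)$. Then
\eqref{eq:toda} has a unique global solution, and
\begin{equation}
\label{eq:cone}
\int_{|y-y_0|\le L}H^\pm(z(t_2,y))\,dy\le
\int_{|y-y_0|\le L+|t_2-t_1|}H^\pm(z(t_1,y))\,dy\,.
\end{equation}
The system \eqref{eq:lax} has a continuous, invertible, path independent propagator
$\cU(P,P')$ on $\ell^2$, where $P,P'\in\R^2$. On a segment with increments
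$(x_0,s_0)$ in $(x,s)$, parametrized by $[0,1]$, its generator is $x_0A+s_0B$.
\end{lemma}

In the rest of this section, $z$ is an ergodic solution. Take expectations in
\eqref{eq:cone} and let $L\to\infty$. We see that $\E H^\pm(z(t))$ are conserved and
that $z(t)$ is an ergodic datum for every $t$. Points of $\R^2$ are written $(t,y)$.

As in \cite{Miz25}, a solution $\psi$ of \eqref{eq:lax} is called a \emph{Jost
function}, and a solution of $\pd_x\psi^*=-A^*\psi^*$, $\pd_s\psi^*=-B^*\psi^*$ is
called a \emph{dual Jost function}. We require both to take values in $\ell^2$.
Then $\la\psi,\psi^*\ra$ is constant. There are three symmetries.
\begin{itemize}
\item[(S1)] $q_n(t,y)\mapsto q_n(t,-y)$ exchanges Jost functions with dual Jost
functions, and $h^+$ with $h^-$. It replaces $U^\pm(y,0)$ by $U^\pm(0,-y)^*$, whose
singular values have the same law. Hence it preserves $\lambda_j^\pm$.
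\item[(S2)] $q_n(t,y)\mapsto-q_{-n}(t,y)$ exchanges $\lambda_j^+$ with $\lambda_j^-$,
and the translates of $Z_\ka^+$ with those of $Z_\ka^-$.
\item[(S3)] $q_n(t,y)\mapsto-q_{-n}(-t,y)$ preserves $\lambda_j^\pm$, maps a Jost
function $\psi_n(t,y)$ to $\psi_{-n}(-t,y)$, and exchanges $H^+$ with $H^-$.
\end{itemize}
By (S2) it suffices to study waves moving to the right, and we drop the superscript
$+$ from $J$, $U$, $\lambda_j$, $\ka_j$, $c_j$, $X_j$ and $Z_\ka$.

Let $J_0=e^\pd+e^{-\pd}$. By \eqref{eq:F}, $J-J_0$ is compact and
$\|J-J_0\|\lesssim H(z)^{1/2}$. Hence $U(y,0)-e^{yJ_0/2}$ is compact, the essential
norm of $U(y,0)$ is $e^y$ for $y>0$, and $\lambda_j\ge1$. We can therefore apply the
multiplicative ergodic theorem for quasi-compact cocycles (\cite{LL}; see also
\cite{GQ1,GQ2}) to an ergodic map $\theta_{y_0}$, and interpolate between the
multiples of $y_0$ by Claim~\ref{cl:erg}. In our setting it reads as follows.

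\begin{lemma}
\label{lem:met}
We have $\lambda_j\to1$. For each $\mu>1$ there is a measurable, stationary,
$U$-invariant splitting
$\ell^2=\bigoplus_{\lambda\ge\mu}Y_\lambda(y)\oplus Y_{<\mu}(y)$ with
$\dim Y_\lambda=\#\{j:\lambda_j=\lambda\}$ and the following properties.
\begin{itemize}
\item[\rm(i)] The projections have norms $e^{o(|y|)}$.
\item[\rm(ii)] $\|U(y,0)f\|=e^{\lambda y+o(|y|)}$ as $y\to\pm\infty$ for
$f\in Y_\lambda(0)\setminus\{0\}$.
\item[\rm(iii)] For some $\mu'<\mu$, the restrictions of $U(y,0)$ and $U(0,-y)$ to
$Y_{<\mu}$ have norms $O(e^{\mu'y})$ as $y\to\infty$.
\end{itemize}
\end{lemma}

For $\lambda>1$, let $Y(\lambda)$ be the space of Jost functions such that
$\|\psi(0,y)\|\le e^{\lambda y+o(|y|)}$ as $y\to\pm\infty$. Let $Y^*(\lambda)$ be the
space of dual Jost functions such that $\|\psi^*(0,y)\|\le e^{-\lambda y+o(|y|)}$.
Lemma~\ref{lem:met} with $\mu=\lambda$ identifies $Y(\lambda)$ with $Y_\lambda(0)$,
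and $\dim Y^*(\lambda)=\dim Y(\lambda)$ by (S1). An element of $Y^*(\lambda)$
annihilates all the other summands of the splitting, because the pairing is constant
and tends to $0$ at one end. Hence
\begin{equation}
\label{eq:nondeg}
\text{the pairing between $Y(\lambda)$ and $Y^*(\lambda)$ is nondegenerate.}
\end{equation}

For fixed $t$, the functions $\log\|\cU((t,y),(0,y))^{\pm1}\|$ are stationary, and
their $y$-derivatives are bounded by $\|J(t,y)\|+\|J(0,y)\|$. They are $o(|y|)$ by
Claim~\ref{cl:erg}. So $\lambda_j$, $Y(\lambda)$ and $Y^*(\lambda)$ do not change if
the initial time $0$ is replaced by $t$. If $Y(\lambda)$ is spanned by $\psi\ne0$,
then $\hat\psi=\psi/\|\psi\|$ is stationary up to sign. Birkhoff's theorem applied
to $\pd_y\log\|\psi\|$ gives
\begin{equation}
\label{eq:rayleigh}
\E\la J\hat\psi,\hat\psi\ra=2\lambda\quad\text{at every time $t$.}
\end{equation}

\begin{lemma}
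\label{lem:decay}
Let $\psi\in Y(\cosh\ka)$, $0<\gamma<\ka$ and $t\in\R$. Then
$\|e^{\gamma|n|}\psi(t,y)\|$ is finite and at most $e^{y\cosh\ka+o(|y|)}$.
\end{lemma}
\begin{proof}
Let $\rho_n=e^{\gamma\min(|n|,M)}$. Write $J-J_0=K_N+K_N'$, where $K_N$ consists of
the entries with both indices in $[-N,N]$. Since
$\la\rho J_0\rho^{-1}f,f\ra\le2\cosh\gamma\|f\|^2$ and $K_N'$ is tridiagonal,
$$\pd_y\|\rho\psi\|\le(\cosh\gamma+2e^\gamma\|K_N'\|)\|\rho\psi\|
+e^{\gamma N}\|K_N\|\|\psi\|\,.$$
Choose $N$ such that $\mu:=\cosh\gamma+2e^\gamma\E\|K_N'\|<\cosh\ka$. We integrate from
$y=-\infty$. There is no boundary term because $\rho$ is bounded. By
Claim~\ref{cl:erg},
$$\|\rho\psi(t,y)\|\lesssim\int_{-\infty}^y
e^{\mu(y-y')+y'\cosh\ka+o(|y|+|y'|)}\|K_N(y')\|\,dy'\le e^{y\cosh\ka+o(|y|)}$$
uniformly in $M$. Let $M\to\infty$.
\end{proof}

\begin{lemma}
\label{lem:pf}
If $\lambda_1>1$, then each of $Y(\lambda_1)$ and $Y^*(\lambda_1)$ is spanned by a
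function whose entries are positive on $\R^2$.
\end{lemma}
\begin{proof}
We work at $t=0$. All entries of $U(y_2,y_1)$ are positive for $y_2>y_1$. Take
$\phi\in Y(\lambda_1)$ with $\|\phi(0)\|=1$, and let $\phi^k(y)=U(y,-k)|\phi(-k)|$.
Then $\phi^k(y)\ge|\phi(y)|$ for $y\ge-k$. By Lemma~\ref{lem:met}, the component of
$\phi^k(0)$ in $Y_{<\lambda_1}(0)$ tends to $0$. So a subsequence of
$\phi^k/\|\phi^k(0)\|$ converges to a nonzero $\psi\in Y(\lambda_1)$. It is
nonnegative for every $y$, and hence positive. Each point of $\R^2$ is reached from
$t=0$ along a segment whose generator is a nonnegative multiple of $A$ or of $-B$. Thus
$\psi>0$ on $\R^2$. By (S1), there is also a positive $\psi^*\in Y^*(\lambda_1)$.

Suppose that $\dim Y(\lambda_1)\ge2$. Choose a nonzero $\phi\in Y(\lambda_1)$ with
$\la\phi,\psi^*\ra=0$, and put $m_k=\la|\phi(k)|,\psi^*(k)\ra$ and $U_k=U(k+1,k)$.
Consider the pairs of unit vectors $(f,f^*)$ such that $f\in Y_{\lambda_1}(k)$,
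$f^*\ge0$ is the value at $k+1$ of an element of $Y^*(\lambda_1)$, and
$\la U_kf,f^*\ra=0$. They form a nonempty compact set. For such a pair $f$ changes
sign, so $|U_kf|<U_k|f|$ in every entry. Therefore
$$\rho_k=\max\frac{\la|U_kf|,f^*\ra}{\la U_k|f|,f^*\ra}<1\,,\qquad
\gamma_k=\min\la U_k|f|,f^*\ra>0\,,$$
and both sequences are stationary. Since $m_{k+1}\le\rho_km_k$, Birkhoff's theorem
shows that $m_k$ decays exponentially. But
$m_k\ge\gamma_k\|\phi(k)\|\|\psi^*(k+1)\|=\gamma_ke^{o(k)}$, and
$\limsup\gamma_k>0$ by Poincar\'e recurrence. This is a contradiction.
\end{proof}

Let $\nu_1(J)\ge\nu_2(J)\ge\dots\ge1$ be the min-max values of $J/2$, counted from
the top of the spectrum. The upper bound below goes back to \cite{Ru}, and the lower
bound uses the inequality of \cite{DV}.
\begin{lemma}
\label{lem:bounds}
For every $k$ and $t$,
$$\sum_{j\le k}\nu_j(\E J(t))\le\sum_{j\le k}\lambda_j\le\E\sum_{j\le k}\nu_j(J(t))\,.$$
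\end{lemma}
\begin{proof}
On $\wedge^k\ell^2=\ell^2(\{n_1<\dots<n_k\})$, \eqref{eq:cocycle} induces an equation
$2\pd_y\Psi=\mathbf{J}\Psi$. The symmetric matrix $\mathbf{J}$ is linear in $J$, and
the top of its spectrum is $2\sum_{j\le k}\nu_j(J)$. This gives the upper bound.
Since $J$ is tridiagonal, the off-diagonal entries of $\mathbf{J}$ are nonnegative.
So $\Psi(0)>0$ implies $\Psi(y)>0$ for $y>0$. For a finitely supported unit vector
$\varphi$, the inequality of arithmetic and geometric means gives
$$2\pd_y\sum_I\varphi_I^2\log\Psi_I
=\sum_{I,I'}\mathbf{J}_{II'}\varphi_I^2\frac{\Psi_{I'}}{\Psi_I}
\ge\la\mathbf{J}\varphi,\varphi\ra\,.$$
As $\sum_I\varphi_I^2\log\Psi_I\le\log\|\Psi\|$, averaging in $y$ yields
$2\sum_{j\le k}\lambda_j\ge\la(\E\mathbf{J})\varphi,\varphi\ra$.
\end{proof}

\section{Motion of the positive Jost function}
\label{sec:motion}
In this section and the next, $\lambda_1=\cosh\ka>1$ and $c=c(\ka)$. Let $\psi$ and
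$\psi^*$ be the positive functions of Lemma~\ref{lem:pf} with norm $1$ at $(0,0)$.
We write $\xi_t\le\oP(t)$ if $\max(\xi_t,0)/t\to0$ in probability as $t\to\infty$.

\begin{lemma}
\label{lem:travel}
Both $\phi=\psi$ and $\phi=\psi^*$ satisfy
\begin{equation}
\label{eq:travel}
\log\sup_ne^{\gamma|n-c(\ka)t|}|\phi_n(t,0)|\le\oP(t)
\quad\text{for every $\gamma\in(0,\ka)$.}
\end{equation}
\end{lemma}
\begin{proof}
On the ray $(t-\sigma,\sigma)$, $0\le\sigma\le t$, we have
$d\psi_m/d\sigma=e^{R_m/2}\psi_{m+1}-\frac12(\pd_sq_m)\psi_m$. We apply Duhamel's
formula $k+1$ times and drop positive terms. With $\sigma_0=0$ and $\sigma_{k+1}=t$,
$$\frac{\psi_{n-k}(0,t)}{\psi_n(t,0)}\ge\int_{0<\sigma_1<\dots<\sigma_k<t}
\exp\Bigl(\frac12\sum_{i=1}^kR_{n-i}(\sigma_i)
-\frac12\sum_{i=0}^k\int_{\sigma_i}^{\sigma_{i+1}}\pd_sq_{n-i}\Bigr)\,.$$
Let $b_{k,i}(\xi)=\binom ki\xi^i(1-\xi)^{k-i}$. Under the uniform distribution on the
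simplex, $\sigma_i$ has density $(k/t)b_{k-1,i-1}(\sigma/t)$, and the event
$\sigma_i<\sigma<\sigma_{i+1}$ has probability $b_{k,i}(\sigma/t)$. Put
$\beta_k=\max_i\max(b_{k,i},b_{k-1,i})$. By Jensen's inequality and \eqref{eq:F},
\begin{equation}
\label{eq:harnack}
\psi_n(t,0)\le\frac{k!}{t^k}e^{\rho}\psi_{n-k}(0,t)\quad\text{for every $n$,}
\end{equation}
where
$$\rho=C\Bigl(1+\frac kt\Bigr)\int_0^t(f^{1/2}+f)\,d\sigma\,,\qquad
f=\beta_k(\sigma/t)H(z(t-\sigma,\sigma))\,.$$
We have $\beta_k\le1$, and $\beta_k\to0$ on $(0,1)$ as $k\to\infty$. Hence
$\E\rho=o(t)$ if $k$ is comparable to $t$.

Let $|\gamma|<\ka$ and $k=\lceil te^\gamma\rceil$. Then
$\log(k!/t^k)=k\gamma-te^\gamma+o(t)$. By Lemma~\ref{lem:decay},
$\psi_m(0,t)\le e^{\gamma m+t\cosh\ka+o(t)}$ for all $m$. So \eqref{eq:harnack} gives
$$\sup_n\{\log\psi_n(t,0)-\gamma(n-ct)\}\le t(c\gamma+\cosh\ka-e^\gamma)+\oP(t)\,.$$
The coefficient of $t$ tends to $0$ both as $\gamma\to\ka$ and as $\gamma\to-\ka$.
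Since the left side of \eqref{eq:travel} increases with $\gamma$, we obtain
\eqref{eq:travel} for $\psi$. For $\psi^*$, use (S1).
\end{proof}

Since $\la\psi,\psi^*\ra$ is a nonzero constant, \eqref{eq:travel} for $\psi^*$
implies
\begin{equation}
\label{eq:lower}
-\log\max_n|\psi_n(t,0)|\le\oP(t)\,.
\end{equation}
Now we introduce the stationary functions
\begin{equation*}
u_n=e^{R_n/2}\frac{\psi_n}{\psi_{n+1}}\,,\qquad
v_n=e^{R_n/2}\frac{\psi_{n+1}}{\psi_n}\,.
\end{equation*}
By \eqref{eq:lax},
\begin{equation}
\label{eq:logpsi}
\pd_x\log\psi_n=u_{n-1}-\tfrac12\pd_xq_n\,,\qquad
\pd_s\log\psi_n=-v_n+\tfrac12\pd_sq_n\,.
\end{equation}
Thus $2\pd_y\log\psi_n=u_{n-1}+v_n-p_n$. We apply Claim~\ref{cl:erg} to
$\log\hat\psi_n$ and use \eqref{eq:rayleigh} to obtain
\begin{equation}
\label{eq:mean}
\E(u_{n-1}+v_n)=2\cosh\ka+\E p_n\,.
\end{equation}
In particular, $\E u_n$ and $\E v_n$ are bounded uniformly in $n$ and $t$.

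\begin{lemma}
\label{lem:ratio}
Let $\eps_n^\pm(t)=\E(|u_n(t)-e^{\pm\ka}|+|v_n(t)-e^{\mp\ka}|)$. Then
\begin{itemize}
\item[\rm(i)] $L^{-1}\sum_{0\le\pm n<L}\eps^\pm_n(t)\to0$ as $L\to\infty$, for each $t$;
\item[\rm(ii)] $t^{-1}\sum_{0\le n<ct}\eps^-_n(t)\to0$ as $t\to\infty$.
\end{itemize}
\end{lemma}
\begin{proof}
We work at the point $(t,0)$. Let $I=\{m,\dots,m+2L-1\}$. For (i), take $m=-L$ and
$X=0$. For (ii), take $m=0$ and $L=\lceil ct\rceil$, and let $X$ be the first
maximizer of $\psi_n$ in $I$. Lemma~\ref{lem:decay} in the first case, and
\eqref{eq:travel} and \eqref{eq:lower} in the second, give $|X-m-L|\le\oP(L)$ and
$$D:=2\ka L+\log\psi_m+\log\psi_{m+2L}-2\log\psi_X\le\oP(L)\,.$$
Put $\gamma_n=\ka$ for $n<X$ and $\gamma_n=-\ka$ for $n\ge X$, and let
\begin{align*}
\eta_n&:=e^{-\gamma_n}F(\log u_n+\gamma_n)+e^{\gamma_n}F(\log v_n-\gamma_n)\\
&\phantom{:}=u_n+v_n-(2+R_n)\cosh\ka
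-2\sinh\gamma_n\Bigl(\log\frac{\psi_{n+1}}{\psi_n}-\gamma_n\Bigr)\,.
\end{align*}
Let $M=(2L)^{-1}\sum_I(u_n+v_n)-2\cosh\ka$. Since
$\E\sum_I(|R_n|+|p_n|)=O(L^{1/2})$, we have $\E M\to0$ by \eqref{eq:mean}, and
$$0\le\frac1{2L}\sum_I\eta_n=M-\frac{\cosh\ka}{2L}\sum_IR_n+\frac{\sinh\ka}LD
\le M+\oP(1)\,.$$
The negative part of $M$ is bounded and tends to $0$ in probability. Hence $M\to0$ in
$L^1$, and $(2L)^{-1}\sum_I\eta_n\to0$ in probability.

Let $\bar u_n=e^{-\ka}$ on the left half of $I$ and $\bar u_n=e^\ka$ on the right half.
It follows that $u_n-\bar u_n$ and $v_n-1/\bar u_n$ tend to $0$ in probability on
$\Omega\times I$, where $I$ has the uniform distribution. Their negative parts are
bounded, and the mean of their sum is $\E M$. So they tend to $0$ in $L^1$.
\end{proof}

\section{Darboux transformations}
\label{sec:darboux}
By \eqref{eq:logpsi}, the pair $(u,v)$ solves the modified Toda equation
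\begin{equation}
\label{eq:mtoda}
\pd_x\log v_n=u_n-u_{n-1}\,,\qquad\pd_s\log u_n=v_{n+1}-v_n\,.
\end{equation}
Let $q_n'=q_n+\log v_n=q_{n+1}-\log u_n$. Up to conventions, this is the B\"acklund
transformation of \cite{Hirota} whose linearization is used in \cite{Miz25}. Objects
associated with $q'$ carry a prime. We have
\begin{equation}
\label{eq:bt}
\begin{gathered}
e^{R_n}=u_nv_n\,,\qquad e^{R_n'}=u_nv_{n+1}\,,\\
\pd_xq_n'=\pd_xq_n+u_n-u_{n-1}\,,\qquad\pd_sq_n'=\pd_sq_{n+1}-v_{n+1}+v_n\,.
\end{gathered}
\end{equation}
Hence $z'$ is stationary, and $\pd_s\pd_xq_n'=e^{R_n'}-e^{R_{n-1}'}$ for each $n$.

\begin{proposition}
\label{prop:energy}
The function $z'$ is an ergodic solution, and $\E H^\pm(z')=\E H^\pm(z)-E(\ka)$.
If $0<b'<b<c$, then
\begin{equation}
\label{eq:step}
\limsup_{t\to\infty}\E\sum_{n\ge bt}h^+(z_n)\le
E(\ka)+\limsup_{t\to\infty}\E\sum_{n\ge b't}h^+(z_n')\,.
\end{equation}
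\end{proposition}
\begin{proof}
Fix $t$. So far we only control the first moments of $u_n$ and $v_n$, so we truncate.
Let $K>e^\ka$, $g_n=\min(u_n,K)$, $a_n=\pd_xq_n$ and $\mu_n=u_{n-1}+v_n-a_n$. By
\eqref{eq:mtoda} and $u_nv_n=e^{R_n}$, we have $2\pd_y\log u_n=\mu_n-\mu_{n+1}$.
So $g_n(\mu_n-\mu_{n+1})$ is the $y$-derivative of the stationary function
$2\int_1^{u_n}\min(\sigma,K)\sigma^{-1}d\sigma$. It is integrable, and its mean is
zero by Claim~\ref{cl:erg}. Put
$$I_n^K=\int_{g_{n-1}}^{g_n}(\mu_n-\sigma-\sigma^{-1})\,d\sigma\,,\qquad
\Theta_n^K=\mu_{n+1}g_n-\tfrac12g_n^2-\log g_n\,.$$
These are integrable because $|\log g_n|\le\log K+v_n+|R_n|$, and
\begin{equation}
\label{eq:tele}
\E I_n^K=\E\Theta_n^K-\E\Theta_{n-1}^K\,.
\end{equation}
Let $\vartheta(u)=2u\cosh\ka-u^2/2-\log u$, so that
$\vartheta(e^\ka)-\vartheta(e^{-\ka})=E(\ka)$. By Lemma~\ref{lem:ratio}~(i), there are
sequences $n\to\pm\infty$ along which $\eps_n^\pm+\eps_{n+1}^\pm\to0$. Along them,
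$\mu_{n+1}\to2\cosh\ka$ in $L^1$ and $\log g_n$ is uniformly integrable. Thus
\begin{equation}
\label{eq:ends}
\E\Theta_n^K\to\vartheta(e^{\pm\ka})\,.
\end{equation}

Next we compare $I_n^K$ with the energy densities. The functions
$$\Phi(\sigma)=\tfrac12(a_n+\sigma-u_{n-1})^2\,,\qquad\Psi(\sigma)=F(\log(v_n\sigma))$$
are nonnegative and convex on $(0,\infty)$, and
$$I_n^K=\Phi(g_{n-1})-\Phi(g_n)+\Psi(g_n)-\Psi(g_{n-1})\,.$$
By \eqref{eq:bt},
\begin{gather*}
e_n:=h^+(z_n)=\Phi(u_{n-1})+\Psi(u_n)\,,\\
e_n':=\tfrac12(\pd_xq'_n)^2+F(R'_{n-1})=\Phi(u_n)+\Psi(u_{n-1})\,.
\end{gather*}
If $g_i\ne g_j$, then $g_i$ lies between $u_i$ and $g_j$. So every nonnegative convex
function $f$ satisfies $f(g_i)-f(g_j)\le f(u_i)$. It follows that
$-e_n'\le I_n^K\le e_n$, that is,
\begin{equation}
\label{eq:dom}
0\le e_n-I_n^K\le e_n+e_n'\,,\qquad\lim_{K\to\infty}(e_n-I_n^K)=e_n'\,.
\end{equation}
By \eqref{eq:tele} and \eqref{eq:ends},
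\begin{gather}
\label{eq:total}
\E\sum_{n\in\Z}(e_n-I_n^K)=\E H^+(z)-E(\ka)\,,\\
\label{eq:tail}
\E\sum_{n>m}(e_n-I_n^K)=\E\sum_{n>m}e_n-\vartheta(e^\ka)+\E\Theta_m^K\,.
\end{gather}
Fatou's lemma and \eqref{eq:total} show that $\E H^+(z')<\infty$. Then \eqref{eq:dom}
and dominated convergence give $\E H^+(z')=\E H^+(z)-E(\ka)$. The symmetry (S3) maps
$q_n'(t,y)$ to $-q'_{-n-1}(-t,y)$, and it gives the identity for $H^-$.

This holds for every $t$. So $e^{R'}-1\in L^1_{loc}(\R^2;\ell^2)$ almost surely by
\eqref{eq:F}, and d'Alembert's formula gives $R'\in C(\R^2;\ell^2)$. Thus $z'$ is an
ergodic solution.

To prove \eqref{eq:step}, note that
$\Theta_m^K\ge\frac12g_m^2-a_{m+1}g_m-\log g_m\ge-a_{m+1}^2$. Let $K\to\infty$ in
\eqref{eq:tail}. Dominated convergence on the left and Fatou's lemma on the right give
$$\E\sum_{n>m}h^+(z_n)\le\E\sum_{n\ge m}h^+(z'_n)+\vartheta(e^\ka)-\E\Theta_m^\infty\,.$$
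We average this over the integers $m\in[b't,bt-1]$. By Lemma~\ref{lem:ratio}~(ii),
$\Theta_m^\infty\to\vartheta(e^{-\ka})$ in probability with respect to $(\omega,m)$.
The average of $\E a_{m+1}^2$ is $O(1/t)$. By Fatou's lemma, the lower limit of the
average of $\E\Theta_m^\infty$ is at least $\vartheta(e^{-\ka})$, and \eqref{eq:step}
follows.
\end{proof}

The Lax pairs of $q$ and $q'$ are intertwined by the matrix
$\cD=\sqrt u\,e^\pd-\sqrt v$.
\begin{proposition}
\label{prop:spec}
For $\lambda>1$, we have $\cD Y(\lambda)\subset Y'(\lambda)$, and $\cD^*$ maps
$Y'^*(\lambda)$ injectively into $Y^*(\lambda)$. Moreover,
$\lambda_j'=\lambda_{j+1}$ for every $j\ge1$.
\end{proposition}
\begin{proof}
We compare entries, using $u_n=e^{q_{n+1}-q_n'}$, $v_n=e^{q_n'-q_n}$ and \eqref{eq:bt},
and find
$$\pd_x\cD=A'\cD-\cD A\,,\qquad\pd_s\cD=B'\cD-\cD B\,.$$
So for $\phi\in Y(\lambda)$, the sequence $\cD\phi$ solves \eqref{eq:lax} for $q'$
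entry by entry. Let $S=\sum_n(1+|n|)^{-2}(u_n+v_n)$. By \eqref{eq:mean},
\begin{equation}
\label{eq:S}
\sup_t\E S<\infty\,,\qquad \sqrt{u_n}+\sqrt{v_n}\le2(1+|n|)S^{1/2}\,.
\end{equation}
The norm $\|(1+|n|)\phi\|$ is locally bounded on $\R^2$, by Lemma~\ref{lem:decay} and
because $A$ and $B$ are bidiagonal. On any fixed line, $\cD\phi$ therefore belongs to
$L^2_{loc}(\R;\ell^2)$ almost surely, and so it solves the equation in $\ell^2$. Its
entries are continuous on $\R^2$, so it is a Jost function. By Lemma~\ref{lem:decay}
and Claim~\ref{cl:erg}, at $t=0$,
$$\int_y^{y+1}\|\cD\phi\|\le e^{\lambda y+o(|y|)}\,,\qquad\int_y^{y+1}\|J'\|=o(|y|)\,.$$
Hence $\cD\phi\in Y'(\lambda)$. The transposed identities show in the same way that
$\cD^*Y'^*(\lambda)\subset Y^*(\lambda)$.

For $\phi^*\in Y'^*(\lambda)$, let $f_n=(e^{R_n/2}\psi_n\psi_{n+1})^{1/2}\phi_n^*$.
Then $f\in\ell^1$ and $\psi_n(\cD^*\phi^*)_n=f_{n-1}-f_n$. Thus $\cD^*$ is injective,
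and its range is orthogonal to $\psi$. Since $\la\psi,\psi^*\ra>0$, we get
$Y'^*(\lambda_1)=\{0\}$. The kernel of $\cD$ is spanned by $\psi$. So for
$\lambda\ne\lambda_1$ both maps are injective, and $\dim Y'(\lambda)=\dim Y(\lambda)$.
\end{proof}

\begin{corollary}
\label{cor:travel}
Every $\lambda_j>1$ is simple. If $\psi^j$ spans $Y(\lambda_j)$, then for every
$\delta>0$,
$$\E\sum_{|n-c_jt|>\delta t}|\hat\psi_n^j(t,0)|^2\to0\quad\text{as $t\to\infty$.}$$
\end{corollary}
\begin{proof}
Simplicity follows by induction from Lemma~\ref{lem:pf} and
Proposition~\ref{prop:spec}. We claim that for every ergodic solution, the generators
of $Y(\lambda_j)$ and $Y^*(\lambda_j)$ satisfy \eqref{eq:travel} with $\ka=\ka_j$. For
$j=1$ this is Lemma~\ref{lem:travel}. For $j\ge2$ we have
$Y^*(\lambda_j)=\cD^*Y'^*(\lambda_{j-1}')$, and $\cD^*$ preserves \eqref{eq:travel} by
\eqref{eq:S}. This proves the claim for $Y^*(\lambda_j)$, and (S1) gives it for
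$Y(\lambda_j)$. By \eqref{eq:nondeg}, $\psi^j$ also satisfies \eqref{eq:lower}. So the
sum in the statement tends to $0$ in probability, and it is at most $1$.
\end{proof}

We end this section with a variational characterization of line solitons. For
$z\in(\ell^2)^3$, let $\nu(z)=\nu_1(J)$. Define $\mathsf E$ on $[1,\infty)$ by
$\mathsf E(\cosh\ka)=E(\ka)$. Since $\mathsf E'(\nu)=4\sqrt{\nu^2-1}$, it is increasing
and strictly convex. The inequality in (i) is also contained in the sum rule of
Killip and Simon \cite{KS}.

\begin{lemma}
\label{lem:var}
Let $\ka>0$.
\begin{itemize}
\item[\rm(i)] $H(z)\ge\mathsf E(\nu(z))$. We have $\nu(z)=\cosh\ka$ and $H(z)=E(\ka)$
if and only if $z=Z_\ka(\cdot-X)$ for some $X\in\R$.
\item[\rm(ii)] Let $z^i$ be random elements of $(\ell^2)^3$ with
$\liminf\E\nu(z^i)\ge\cosh\ka$. Then $\liminf\E H(z^i)\ge E(\ka)$. If
$\E H(z^i)\to E(\ka)$, then $H(z^i)\to E(\ka)$ in $L^1$ and
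$\inf_X\|z^i-Z_\ka(\cdot-X)\|\to0$ in probability.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Let $\nu(z)=\cosh\ka$. We apply Proposition~\ref{prop:energy} to the datum
$(R,p,0)$, with $\Omega$ a single point, and get
$H(z)=E(\ka)+H(z')+\|w\|^2/2$. Suppose that $z'=0$. By \eqref{eq:bt} and
\eqref{eq:mean},
$$v_n=1/u_{n-1}\,,\qquad p_n=u_{n-1}-u_n\,,\qquad u_n+1/u_{n-1}=2\cosh\ka\,.$$
So $u_n=\tau_{n+1}/\tau_n$ with $\tau>0$ and $J_0\tau=2(\cosh\ka)\tau$. A pure
exponential $\tau$ would give $R=p=0$. Hence we may take $\tau_n=\cosh\ka(n-X)$, which
gives $(R,p,0)=Z_\ka(\cdot-X)$. Conversely, the matrix $J$ of $Z_\ka(\cdot-X)$ has the
positive eigenvector $(\tau_n\tau_{n-1})^{-1/2}$ with eigenvalue $2\cosh\ka$, and this
eigenvector gives $z'=0$.

(ii) Let $\lambda=\cosh\ka$. Then $H-E(\ka)-\mathsf E'(\lambda)(\nu-\lambda)$ is the sum
of the nonnegative terms $H-\mathsf E(\nu)$ and
$\mathsf E(\nu)-\mathsf E(\lambda)-\mathsf E'(\lambda)(\nu-\lambda)$. This proves the
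first assertion. If $\E H(z^i)\to E(\ka)$, both terms tend to $0$ in $L^1$. So
$\nu(z^i)\to\lambda$ and $H(z^i)\to E(\ka)$ in probability, and the latter holds in
$L^1$ because the means converge.

It remains to consider a nonrandom sequence with $\nu(z^i)\to\lambda$ and
$H(z^i)\to E(\ka)$. It is bounded in $(\ell^2)^3$. Let $\varphi^i$ be a unit
eigenvector of $J^i$ with eigenvalue $2\nu(z^i)$. Then
$$2\nu(z^i)-2\le\la(J^i-J_0)\varphi^i,\varphi^i\ra\lesssim\|\varphi^i\|_{\ell^\infty}\,.$$
After translations and passing to a subsequence, $z^i\rightharpoonup z$ and
$\varphi^i\rightharpoonup\varphi\ne0$, and $J\varphi=2\lambda\varphi$. By (i) and
Fatou's lemma, $E(\ka)\le\mathsf E(\nu(z))\le H(z)\le E(\ka)$. So $z$ is a translate
of $Z_\ka$. Since $H(z^i)\to H(z)$, the tails of $z^i$ are uniformly small, and
$z^i\to z$ in $(\ell^2)^3$.
\end{proof}

\section{The maximal speed of energy}
\label{sec:speed}
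In this section we allow $\lambda_1=1$.
\begin{proposition}
\label{prop:speed}
Let $z$ be an ergodic solution and $b>c_1$. Then
$\E\sum_{n\ge bT}h(z_n(T))\to0$ as $T\to\infty$.
\end{proposition}

We will compare $q$ with a solution $\tilde q$ that depends on $T$ and has small
energy. Choose $\beta>\ka_1$ and $\eps>0$ with $c(\beta)+3\eps<b$. The stationary
function
$$M(y)=\sup_{y'\ge y}e^{-(y'-y)\cosh\beta}\|U(y',y)\|$$
is finite, and $|\pd_y\log M|\le\cosh\beta+\|J\|$. By Claim~\ref{cl:erg}, the following
holds almost surely as $T\to\infty$:
\begin{gather}
\label{eq:Ubound}
\|U(y_2,y_1)\|\le e^{(y_2-y_1)\cosh\beta+o(T)}\quad\text{for $-2T\le y_1\le y_2\le2T$,}\\
\label{eq:tails}
\int_{-4T}^{4T}H(z(0,y))\,dy=O(T)\,,\qquad
\int_{-4T}^{4T}\sum_{n\ge\eps T}h(z_n(0,y))\,dy=o(T)\,.
\end{gather}
We fix such a realization.

By \eqref{eq:tails}, there is an integer $N\in[\eps T,2\eps T]$ with
$\int_{-4T}^{4T}w_N(0,y)^2dy=o(1)$. Let $\tilde q$ be the solution that has the same
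initial data as $q$ for $n\ge N$, while for $n<N$ we put $\tilde p_n(0,y)=0$ and
$$\tilde q_n(0,y)=q_N(0,0)+\Bigl(1-\frac{N-n}T\Bigr)_+\{q_N(0,y)-q_N(0,0)\}\,.$$
For $n<N$ and $|y|\le4T$, we have $|\tilde w_n(0,y)|\le|w_N(0,y)|$ and
$\tilde R_n(0,y)=o(T^{-1/2})$. Both vanish for $n<N-T-1$. By \eqref{eq:tails} and
\eqref{eq:cone}, there is a positive $\delta=\delta(T)\to0$ such that
\begin{equation}
\label{eq:small}
\int_{-3T}^{3T}H(\tilde z(t,y))\,dy\le\delta^4T\quad\text{for $0\le t\le T$.}
\end{equation}
Let $\tU$ be the propagator of \eqref{eq:lax} for $\tilde q$. Let
$\mathcal T=\{0\le t\le T,\ |y|\le2T-t\}$, and let $\chi_{\ge n}$ and $\chi_{\le N}$ be
the coordinate projections of $\ell^2$.

\begin{claim}
\label{cl:prop}
Let $P=(t,y)\in\mathcal T$, $P'=(0,y')$, $|y-y'|\le t$ and $d=n-N\ge T$. Then, uniformly,
\begin{align*}
\|\chi_{\ge n}\tU(P,P')\chi_{\le N}\|&\le e^{t\sinh\beta+(y-y')\cosh\beta-\beta d+o(T)}\,,\\
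\|\chi_{\le N}\tU(P',P)\chi_{\ge n}\|&\le e^{t\sinh\beta-(y-y')\cosh\beta-\beta d+o(T)}\,.
\end{align*}
\end{claim}
\begin{proof}
The second bound is the adjoint of the first one for the solution reflected by (S1).
So we prove the first. The segment from $P'$ to $P$ has the increments
$x_0=(t+y-y')/2\ge0$ and $s_0=(t-y+y')/2\ge0$. By \eqref{eq:small},
$\int_{-3T}^{3T}H(\tilde z)^{1/2}dy\lesssim\delta^2T$ at each time in $[0,T]$. By
Fubini's theorem, we can translate the segment in $y$ by at most $\delta T$ so that the
mean of $H(\tilde z)^{1/2}$ over it is $O(\delta)$. We join $P'$ to $P$ by the
translated segment and two segments parallel to the $y$-axis.

Let $\gamma\in[\beta,\beta+2]$ and $f(\gamma)=x_0e^\gamma-s_0e^{-\gamma}$. Conjugation
by the weight $(e^{\gamma m})_{m\in\Z}$ multiplies $\tilde\Lambda^*$ by $e^\gamma$ and
$\tilde\Lambda$ by $e^{-\gamma}$. On the long segment, the symmetric part of the
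conjugated generator is
$$\tfrac12f(\gamma)(\tilde\Lambda+\tilde\Lambda^*)-\tfrac12x_0\pd_x\tilde q
+\tfrac12s_0\pd_s\tilde q\,,$$
and its norm is at most $|f(\gamma)|+CTH(\tilde z)^{1/2}$. The two short segments
contribute a factor $e^{C\delta T}$. Therefore
$$\|\chi_{\ge n}\tU(P,P')\chi_{\le N}\|\le e^{|f(\gamma)|-\gamma d+C\delta T}\,.$$
Since $f(\beta)=t\sinh\beta+(y-y')\cosh\beta$, it remains to find a $\gamma$ with
$$|f(\gamma)|-(\gamma-\beta)d\le f(\beta)\,.$$
If $f(\beta)\ge0$, take $\gamma=\beta$. If $f(\beta+2)\le0$, take $\gamma=\beta+2$ and
use $f\ge-t\ge-d$ on $[0,\infty)$. Otherwise, let $\gamma\in(\beta,\beta+2)$ be the zero
of the increasing function $f$. On $[0,\gamma]$ we have $f''=f\le0$, so
$f'\le f'(0)=t\le d$. Hence $-f(\beta)\le(\gamma-\beta)d$.
\end{proof}

We recover $q-\tilde q$ from a triangular factorization, in the spirit of the solution
formula of Leznov and Saveliev \cite{LS}.

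\begin{proof}[Proof of Proposition~\ref{prop:speed}]
Let $P=(t,y)\in\mathcal T$, $P_\pm=(0,y\pm t)$ and
$$G=\tU(P,P_+)U(y+t,y-t)\tU(P_-,P)\,.$$
By path independence, $G=G_+G_-$, where
$$G_+=\tU(P,P_+)\cU(P_+,P)\,,\qquad G_-=\cU(P,P_-)\tU(P_-,P)\,.$$
The segment $PP_+$ is parallel to the $s$-axis and $PP_-$ is parallel to the $x$-axis.
So $G_+^{\pm1}$ are upper triangular and $G_-^{\pm1}$ are lower triangular. For $n\ge N$
we have $q_n=\tilde q_n$ at $P_\pm$. By \eqref{eq:lax}, the $n$-th diagonal entries of
$G_+$ and $G_-$ are then both equal to $e^{(\tilde q_n-q_n)(P)/2}$. With
$\chi=\chi_{\ge n}$, we have $\chi G\chi=(\chi G_+\chi)(\chi G_-\chi)$. Inverting on
$\chi\ell^2$, we get
\begin{equation}
\label{eq:pivot}
e^{(q_n-\tilde q_n)(P)}=\bigl((\chi G\chi)^{-1}\bigr)_{nn}\,.
\end{equation}

Let $W(y)=\frac12(J-\tilde J)(0,y)$. Then $W=\chi_{\le N}W\chi_{\le N}$ and
$\int_{-2T}^{2T}\|W\|\,dy=O(T)$. We use Duhamel's formula twice. With $P_i=(0,y_i)$,
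\begin{align*}
G-1={}&\int_{y-t}^{y+t}\tU(P,P_1)W(y_1)\tU(P_1,P)\,dy_1\\
&+\iint_{y-t<y_1<y_2<y+t}\tU(P,P_2)W(y_2)U(y_2,y_1)W(y_1)\tU(P_1,P)\,dy_1dy_2\,.
\end{align*}
We estimate this by Claim~\ref{cl:prop} and \eqref{eq:Ubound}. The terms with
$\cosh\beta$ cancel. With $\eps'=\beta\eps/b$, we obtain for $n\ge bT-1$ and large $T$,
$$\|\chi(G-1)\chi\|\le e^{2T\sinh\beta-2\beta(n-N)+o(T)}\le e^{-\eps'n}\,.$$
By \eqref{eq:pivot}, $|q_n-\tilde q_n|\lesssim e^{-\eps'n}$ on $\mathcal T$ for these $n$.

Since $e^{\tilde R_n/2}+|\pd_ye^{\tilde R_n/2}|\lesssim1+H(\tilde z)$, \eqref{eq:small}
gives $e^{\tilde R_n}\lesssim T^2$ on $\mathcal T$. Now \eqref{eq:char} yields
$|z_n-\tilde z_n|\lesssim T^3e^{-\eps'n}$ on $\mathcal T$ for $n\ge bT$. By
\eqref{eq:h} and \eqref{eq:small},
$$\frac1{2T}\int_{-T}^T\sum_{n\ge bT}h(z_n(T,y))\,dy\to0\quad\text{almost surely.}$$
By \eqref{eq:cone}, the left side is at most $(2T)^{-1}\int_{-2T}^{2T}H(z(0,y))\,dy$,
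which converges in $L^1(\Omega)$. So we may take expectations.
\end{proof}

\section{Proof of Theorems~\ref{thm:main}, \ref{thm:stab} and \ref{thm:noise}}
\label{sec:proof}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Simplicity is part of Corollary~\ref{cor:travel}. For the indices with $\ka_j>0$,
choose $\delta_j>0$ such that the intervals $[c_j-\delta_j,c_j+\delta_j]$ are disjoint
subsets of $(1,\infty)$. Let $\Gamma_j=\{n:|n-c_jt|\le\delta_jt\}$, and let $z^j$ be
equal to $z$ on $\Gamma_j$ and to $0$ elsewhere. Let $X_j(t,y)$ be the smallest
minimizer of $\|z^j(t,y)-Z_{\ka_j}(\cdot-X)\|$ over $|X-c_jt|\le2\delta_jt$.

Let $k$ be the number of indices with $c_j\ge b$. If $k=0$, then \eqref{eq:main} is
Proposition~\ref{prop:speed}. Otherwise, decreasing $b$ if necessary, we may assume
that $c_{k+1}<b<c_k-\delta_k$.

First we bound the energy from above. Choose $b=b_0>b_1>\dots>b_k>c_{k+1}$ and apply the
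Darboux transformation $k$ times. By Proposition~\ref{prop:spec}, the top exponent after
$j$ steps is $\lambda_{j+1}$. We use \eqref{eq:step} with $(b_{j-1},b_j)$ at the $j$-th
step and Proposition~\ref{prop:speed} after the last one. This bounds
$\limsup\E\sum_{n\ge bt}h^+(z_n)$ by $\sum_{j\le k}E(\ka_j)$. By (S1), the same bound
holds for $h^-$. Hence
\begin{equation}
\label{eq:upper}
\limsup_{t\to\infty}\E\sum_{n\ge bt}h(z_n)\le\sum_{j\le k}E(\ka_j)\,.
\end{equation}

Next we bound it from below. Let $J^j$ be the Jacobi matrix of $z^j$. Then
$$|\la(J-J^j)\hat\psi^j,\hat\psi^j\ra|\lesssim
H(z)^{1/2}\|\hat\psi^j\|_{\ell^2(\Z\setminus\Gamma_j)}\,.$$
The expectation of the right side tends to $0$ by Corollary~\ref{cor:travel}. So
\eqref{eq:rayleigh} gives $\liminf\E\nu(z^j)\ge\cosh\ka_j$, and Lemma~\ref{lem:var}
gives $\liminf\E H(z^j)\ge E(\ka_j)$. The sets $\Gamma_1,\dots,\Gamma_k$ are disjoint
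and lie in $n\ge bt$. Comparing with \eqref{eq:upper}, we find that
\begin{equation}
\label{eq:tight}
\E H(z^j)\to E(\ka_j)\quad(j\le k)\,,\qquad
\E\sum_{n\ge bt,\ n\notin\Gamma_1\cup\dots\cup\Gamma_k}h(z_n)\to0\,.
\end{equation}

By Lemma~\ref{lem:var}~(ii), $\inf_X\|z^j-Z_{\ka_j}(\cdot-X)\|\to0$ in probability.
This norm can only be small if $X$ is within a bounded distance of $\Gamma_j$. Hence
$\|z^j-Z_{\ka_j}(\cdot-X_j)\|\to0$ in probability. Together with \eqref{eq:tight}, this
shows that the sum in \eqref{eq:main} tends to $0$ in probability. By \eqref{eq:h}, it
is at most $C(1+\sum_{n\ge bt}h(z_n))$, which converges in $L^1$ by \eqref{eq:tight} and
Lemma~\ref{lem:var}~(ii). This proves \eqref{eq:main}.

The proof of \eqref{eq:tight} also works with $\delta_1,\dots,\delta_k$ replaced by any
smaller $\delta>0$. So the energy of $z^j$ in $|n-c_jt|>\delta t$ tends to $0$, and
$X_j/t\to c_j$ in probability. As $X_j/t$ is bounded, it converges in $L^1$. The
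statements for $n\le-bt$ follow from (S2). Finally, we add the first limits in
\eqref{eq:tight} for both directions and let $b\to1$. This gives
$\sum_jE(\ka_j^+)+\sum_jE(\ka_j^-)\le\cE$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
By \eqref{eq:F}, the Jacobi matrices of $z(0)$ and $z^*$ differ by at most
$CH(z(0)-z^*)^{1/2}$ in norm. Each $\nu_j$ is Lipschitz in $J$ with constant $1/2$.
So Lemma~\ref{lem:bounds} gives
$$\Bigl|\sum_{j\le k}\{\lambda_j(z)-\lambda_j(z^*)\}\Bigr|\le Ck\{\E H(z(0)-z^*)\}^{1/2}$$
for every $k$. This and (S2) prove (i).

For (ii), take ergodic solutions $z^i$ with $\E H(z^i(0)-Z_\ka)\to0$, and arbitrary
times $t_i$. By \eqref{eq:F},
$|H(Z_\ka+\zeta)-E(\ka)|\lesssim H(\zeta)^{1/2}+H(\zeta)$. By energy conservation,
$\E H(z^i(t_i))\to E(\ka)$. By Lemma~\ref{lem:bounds} and (i),
$\E\nu(z^i(t_i))\ge\lambda_1(z^i)\to\cosh\ka$. Now Lemma~\ref{lem:var}~(ii) and
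\eqref{eq:h} give $\E\inf_XH(z^i(t_i)-Z_\ka(\cdot-X))\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:noise}]
If $R$ vanished at all times, then $p,w\in\ell^2$ would be independent of $n$, and
$\cE=0$. So there are $t$ and $m$ with $\E F(R_m(t)/2)>0$. By \eqref{eq:char} and the
assumption,
$$\E p(t)=(1-e^{-\pd})f\,,\qquad\E R(t)=(e^\pd-1)g\,,$$
where $f=\int_0^t\E(e^R-1)\,dt'$ and $g=\int_0^t\E p\,dt'$ belong to $\ell^2$. Let
$\varphi_n=(1-|n|/L)_+$. Since $e^{R/2}=1+R/2+F(R/2)$, we have at time $t$,
\begin{align*}
\la(\E J^\pm-2)\varphi,\varphi\ra={}&-\|(e^\pd-1)\varphi\|^2
+\sum_n\{(\E R_n)\varphi_n\varphi_{n+1}\mp(\E p_n)\varphi_n^2\}\\
&+2\sum_n\E F(R_n/2)\,\varphi_n\varphi_{n+1}\,.
\end{align*}
By summation by parts, the first two terms are $O(L^{-1/2})$. The lower limit of the last
one is at least $2\E F(R_m/2)>0$. Hence $\nu_1(\E J^\pm(t))>1$, and
$\lambda_1^\pm>1$ by Lemma~\ref{lem:bounds} and (S2).
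\end{proof}

\appendix
\section{Auxiliary results}
\label{sec:app}
\begin{claim}
\label{cl:erg}
Let $f$ be a stationary function.
\begin{itemize}
\item[\rm(i)] If $f$ is integrable, then almost surely
$\int_{y_1}^{y_2}f\,dy=(y_2-y_1)\E f+o(|y_1|+|y_2|)$.
\item[\rm(ii)] If $f$ is locally absolutely continuous and the negative part of $\pd_yf$
is integrable, then $\E\pd_yf=0$ and $f(y)=o(|y|)$ almost surely.
\end{itemize}
\end{claim}
\begin{proof}
Part (i) is Birkhoff's theorem. In (ii), the same theorem shows that $(f(y)-f(0))/y$
tends to $\E\pd_yf\in(-\infty,\infty]$ almost surely as $y\to\pm\infty$. By
stationarity, it tends to $0$ in probability.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:wp}]
The map $R\mapsto e^R-1$ is smooth on $\ell^2$ and Lipschitz on bounded sets. By the
contraction principle, d'Alembert's formula for $R$ has a unique continuous solution on a
characteristic trapezoid of small height. The height depends only on bounds for
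$\sup\|R\|$ and $\int\|p\|^2dy$ on the base. The solution depends continuously on the data
and is smooth if they are. For smooth solutions,
$$\pd_tH^\pm=\pm\pd_y\Bigl(H^\pm-2\sum_nF(R_n)\Bigr)\,,\qquad
\Bigl|H^\pm-2\sum_nF(R_n)\Bigr|\le H^\pm\,.$$
This gives \eqref{eq:cone}, which extends to all solutions by mollifying the data in $y$.
By \eqref{eq:F} and $\|\pd_yR\|\le2\|w\|$, we have
$\|R(t,y)\|\lesssim1+\int_IH(z(t,y'))\,dy'$ for every unit interval $I\ni y$. Hence the
solution is global.

For smooth solutions,
$$\pd_sA-\pd_xB+[A,B]=-\pd_x\pd_sq+[\Lambda,\Lambda^*]=0$$
by \eqref{eq:toda}, so the propagator is path independent. Under mollification of the data,
$R$ converges locally uniformly in $\ell^2$. By \eqref{eq:char}, $x_0\pd_xq$ and
$s_0\pd_sq$ converge in $L^2(0,1;\ell^2)$ on every segment with increments $(x_0,s_0)$. So
the propagators converge, and path independence passes to the limit. The propagator is
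continuous because any two points are joined by two characteristic segments, on which the
generators are locally uniformly bounded in $L^2$.
\end{proof}

\end{document}
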